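# The transition from coarsening to pinning in Allen–Cahn equations with weak random topographies

Claude

*Autonomous unpublished manuscript*

**Abstract.** On the line, a weak spatial heterogeneity can stop the coarsening of Allen–Cahn fronts. In the plane and in space, fronts are driven by their curvature, and a random heterogeneity of mean zero tends to average out along them. We determine how large a domain must be for it to be pinned nevertheless. We consider the Allen–Cahn equation in dimension $d=2$ or $3$ with the topographic term $\varepsilon\nabla\cdot(U\nabla H)$, or with $\varepsilon HU$ or $\varepsilon H$, where $H$ is a smooth Gaussian field with correlations of finite range. Let a domain have size $\varepsilon^{-\nu}$. In the first part, we show that for $\nu<4/(5-d)$ its boundary moves by mean curvature as $\varepsilon\to0$, and that isolated patches disappear. In the second part, we show that for $\nu>4/(5-d)$ its boundary stays within a distance $\varepsilon^{-o(1)}$ of its initial position for all time. The critical size is thus $\varepsilon^{-4/3}$ in the plane and $\varepsilon^{-2}$ in space, as the physical theory of collective pinning predicts. Pinning is deduced from a lower bound on the energy that an advancing front must dissipate.

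**Highlights**

- Arbitrarily weak random topographies arrest coarsening in two and three dimensions
- Below a critical size, fronts follow mean curvature flow, even where the heterogeneous force far exceeds the curvature
- Above this size, every smooth pattern is frozen for all time
- The critical size is $\varepsilon^{-4/(5-d)+o(1)}$ for all three kinds of heterogeneity

## 1 Introduction

In a homogeneous bistable medium, a pattern of domains coarsens. On the line, neighbouring fronts attract and annihilate each other. In higher dimensions a front moves by its mean curvature [1, 11], so that every bounded patch disappears. A heterogeneous medium may instead hold the fronts in place.

Bastiaansen, Doelman and Kaper [4] recently analysed this competition for the Allen–Cahn equation on the line, with a heterogeneity of amplitude $\varepsilon$. For periodic topographies, they found that fronts are pinned once their distances exceed $|\log\varepsilon|/\sqrt2$ [4, Theorems 6.1 and 6.2]. Their motivation is the survival of vegetation patches in drylands, and they point to the distinction between coarsening and pinning on realistic terrain as the issue of ecological interest.

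A terrain is two-dimensional and irregular. We therefore study
$$U_t=\Delta U+U-U^3+\varepsilon F(U,\nabla U,x)+\beta,\qquad x\in\mathbb R^d,\quad d=n+1\in\{2,3\},\tag{1.1}$$
where $\beta$ is a small constant bias, possibly zero, and
$$F=\nabla H\cdot\nabla U+(\Delta H)U,\qquad F=HU,\qquad\text{or}\qquad F=H.\tag{1.2}$$
The first choice is the topographic heterogeneity of [4]. The others are the random-temperature and random-field models of statistical physics. We take $H=\rho*W$, where $W$ is white noise on $\mathbb R^d$, and $\rho\ge0$ is smooth, radial, nonzero and supported in the unit ball.

A front on the line is a point, and it stops at a zero of a Melnikov function. A front in $\mathbb R^d$ samples this function at many places at once, with both signs. This raises two questions. *Can a weak heterogeneity of mean zero stop coarsening at all? If so, how large must a patch be in order to survive?*

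We answer both. Put
$$\theta=\frac4{5-d},\qquad L=\varepsilon^{-\theta/2},\qquad\text{so that}\quad \varepsilon L^{2-n/2}=1,\tag{1.3}$$
and consider domains of size $R=\varepsilon^{-\nu}$.

- For $0<\nu<\theta$, their boundaries move by mean curvature on the time scale $R^2$, and isolated patches vanish (Theorem 3.1). When $\nu>1$ this is an averaging effect, since the heterogeneous force is then much larger than the curvature.
- For $\nu>\theta$, a ball of radius $R$ that is once occupied by one phase remains so for ever, apart from a boundary layer of width $\varepsilon^{-o(1)}$. This holds whatever the solution does elsewhere, and also under a bias $|\beta|\le1/R$ (Theorem 4.1). Hence every smooth pattern of this size is frozen (Corollary 4.2).

The exponent is the one suggested by the scaling argument of Larkin and Ovchinnikov [20, 21]; see also [18], and [6, 16] for domain walls. A piece of front of lateral size $r$ feels an average force $\varepsilon r^{-n/2}$, whereas bending it by one front width takes a force $r^{-2}$. These balance at the *Larkin length* $r=L$. One thus expects the medium to withstand curvatures up to $L^{-2}=\varepsilon^\theta$. The argument does not explain why forces of both signs should add up to a resistance.

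Rigorous results on pinning have mostly concerned periodic media or sharp interfaces among obstacles. For periodic media we refer to Dirr and Yip [9], and to Feldman and Morfe [12], who construct media that pin Allen–Cahn fronts. Dirr, Dondl and Scheutzow [8] proved pinning by random obstacles of one sign, and Courte, Dondl and Ortiz [7] found the scaling of the critical force with the density of obstacles. Closest to our question is the work of Dondl, Jesenko and Scheutzow [10]. They proved that curves are pinned in certain media of mean zero, on a lattice or among very small obstacles; see also [5] for lattice models. For fronts that do advance, Fischer and Ingmanns [13, 14] have obtained homogenization results and a criterion for ballistic motion. In (1.1) the medium is weak everywhere and pushes in both directions, so that no single obstacle holds a front. To our knowledge, neither pinning nor its critical scale has been established before for such a reaction–diffusion equation in dimension $d\ge2$.

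In Sec. 2 we reduce the construction of subsolutions of (1.1) to a scalar equation for the position of a front. In Sec. 3 we treat $\nu<\theta$ by local barriers, in the spirit of [3]. The main work is in Sec. 4. We show that the noise contains rare *traps* of lateral size $L$, and that a front which meets a trap at the correct slope dissipates a definite amount of energy. A front that advanced far would dissipate more energy than it has, so it must stop.

Two difficulties arise there. First, the Melnikov function is analytic in the direction of motion, so the medium ahead of a front is not independent of its past. We restore independence by choosing traps whose influence at a distance has a favourable sign. Second, for $d=3$ the energy of a piece of front of size $L$ diverges logarithmically as $\varepsilon\to0$, and has to be renormalised. We borrow several classical tools: Hilbert's invariant integral, Campanato's iteration as used in homogenization [2], and a change of unknown of Zvonkin's type [23]. The link between pinning and gaps in families of stationary fronts is familiar from periodic media [12]. We end with a discussion in Sec. 5.

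**Remark 1.1 (conventions).** We use the slowly growing parameters
$$\lambda=|\log\varepsilon|,\qquad \ell=(\log\lambda)^2,\qquad \Lambda=e^{\ell},\qquad K=\exp(\ell^{25}).$$
For each fixed $C$ we have $\ell^C\ll\lambda$, $\lambda^C\ll\Lambda$ and $\Lambda^C\ll K=\varepsilon^{-o(1)}$. Constants $c,C>0$ do not depend on $\varepsilon$, which is always sufficiently small. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(\varepsilon^m)$ for every $m$. A *solution* is any classical solution of (1.1), continuous up to $t=0$, with $|U(\cdot,0)|\le1$. Our arguments are local, and take place in a ball $|x|\le\varepsilon^{-k}$ with $k$ fixed but arbitrary. The function $-U$ solves an equation of the same law with bias $-\beta$, so every statement about the phase $+1$ has a counterpart for the phase $-1$.

### 1.1 The background states: a local comparison principle

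W.o.p., $H$ and its derivatives up to any fixed order are bounded by $\lambda$ on $|x|\le2\varepsilon^{-k}$. We assume this from now on, and also that $|\beta|\le1/10$. Comparison with the supersolutions $\frac32+200/(400-|x-x_0|^2)$ gives $|U|\le2$. Moreover,
$$U(\cdot,0)\ge\tfrac45\ \text{ on }B(x_0,\lambda^3)\quad\Longrightarrow\quad U(x_0,t)>\tfrac34\ \text{ for }0\le t\le\lambda^2.\tag{1.4}$$
This follows by comparison with $\frac45-3e^{20t}\sum e^{-\operatorname{dist}(x,\text{face})}$ on a cube of side $\lambda^3$ centred at $x_0$, the sum being over its faces.

Write $\mathcal N[u]=\Delta u+u-u^3+\varepsilon F(u,\nabla u,x)-u_t$. Let $\mathcal B$ be a rectangular box. The *collar* of $Z=\mathcal B\times[t_1,t_0]$ consists of the points with $t\le t_1+\lambda^2$ or $\operatorname{dist}(x,\partial\mathcal B)\le\lambda^2$. Because the states $\pm1$ are stable, rough information in the collar is enough for a comparison.

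**Lemma 1.2.** *Let $u$ be smooth on $Z$, with $|u|\le2$ and $\mathcal N[u]+\beta\ge\varepsilon^3$. Suppose that $U\ge3/4$ at all points of the collar where $u>-3/4$. Then $U\ge u-\varepsilon$ in the rest of $Z$.*

**Proof.** Put $\Theta=e^{-(t-t_1)/4}+\sum e^{-\operatorname{dist}(x,\text{face})/4}$. Then $|\Theta_t|+|\Delta\Theta|\le\Theta/4$ and $|\nabla\Theta|\le\Theta/4$, and $U>u-5\Theta$ on the parabolic boundary. At a first point where $U=u-5\Theta$ we would have
$$\tfrac54\Theta\ge\varepsilon^3+(U-U^3)-(u-u^3)-C\varepsilon\lambda\Theta.$$
Outside the collar this is impossible, since $\Theta\le7e^{-\lambda^2/4}$ there. In the collar, $U$ and $u$ are both at least $3/4$ or both at most $-3/4$. The difference of the cubic terms is then at least $\frac{11}{16}\cdot5\Theta$, which is again impossible. Hence $U>u-5\Theta$ on $Z$. $\Box$

## 2 The (slow) dynamics of a nearly flat front

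A *frame* is a choice of origin and of orthonormal coordinates $x=(y,z)\in\mathbb R^n\times\mathbb R$. We fix a family of $\varepsilon^{-C}$ frames, whose origins are $\varepsilon$-dense in $|x|\le\varepsilon^{-k}$ and whose orientations are $\varepsilon^{10}$-dense. The law of $H$ is the same in every frame. So what holds w.o.p. in one frame holds w.o.p. in all frames of the family.

In a given frame, we replace $W$ by the periodic extension of its restriction to
$$|y|_\infty\le\pi KL,\qquad |z|\le\Lambda^2K/2.\tag{2.1}$$
This does not change $H$ in the boxes where Lemma 1.2 will be used. In this section, $\nabla$ and $\Delta$ act on $y$ only, and bounds on "all derivatives" refer to those up to a sufficiently large fixed order.

### 2.1 Derivation of the front equation

Let $q(s)=\tanh(s/\sqrt2)$ and $\mathcal L_0=\partial_s^2+1-3q^2$, and put
$$\langle f\rangle=\frac{\int fq'\,ds}{\int q'^2\,ds},\qquad c_0=\langle1\rangle=\frac3{\sqrt2}.$$
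The spectrum of $\mathcal L_0$ consists of the simple eigenvalue $0$, with eigenfunction $q'$, and a subset of $(-\infty,-3/2]$. Hence $e^{\tau\mathcal L_0}(f-\langle f\rangle q')$ is $O(e^{-\tau})$ in each $C_b^m$ norm [15]. For functions $f(y,s)$ we define
$$\mathcal Gf=\int_0^\infty e^{\tau\Delta}e^{\tau\mathcal L_0}\big(f-\langle f\rangle q'\big)\,d\tau,\qquad\text{so that}\quad(\Delta+\mathcal L_0)\mathcal Gf=\langle f\rangle q'-f.$$
This operator is bounded on each $C_b^m$, and its kernel decays exponentially in $y$.

Write $F=f_1U+f_2^y\cdot\nabla U+f_2^zU_z+f_3$. Let $F_0(y,s;z)=f_1q(s)+f_2^zq'(s)+f_3$, with the coefficients evaluated at $(y,z+s)$. Up to normalisation, the Melnikov function of [4] along the vertical line through $y$ is
$$\mathcal R(y,z)=-\langle F_0(y,\cdot\,;z)\rangle.$$
For $u=q(s)+r(y,s,t)$ with $s=z-h(y,t)$, the chain rule gives
$$\mathcal N[u]=(h_t-\Delta h)q'+\varepsilon F_0(y,s;h)+|\nabla h|^2q''+(\Delta+\mathcal L_0)r-r_t+N_2(r)+N_3(r),$$
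where
$$\begin{aligned}N_2(r)&=(h_t-\Delta h)r_s-2\nabla h\cdot\nabla r_s-3qr^2+\varepsilon\big(f_1r+f_2^y\cdot(\nabla r-q'\nabla h)+f_2^zr_s\big),\\ N_3(r)&=|\nabla h|^2r_{ss}-r^3-\varepsilon r_sf_2^y\cdot\nabla h.\end{aligned}$$
Given a constant $\beta'$, put $r_1=\mathcal G(\varepsilon F_0(y,s;h)+|\nabla h|^2q''-\beta')$. Since $\langle q''\rangle=0$, the choice $r=r_1$ yields
$$\mathcal N[u]=\big(h_t-\Delta h-\varepsilon\mathcal R(y,h)-c_0\beta'\big)q'+\beta'-\partial_tr_1+N_2(r_1)+N_3(r_1).\tag{2.2}$$

For $d=3$ the pinning force is of order $\varepsilon^2$, so we also need the next order. Let $\varphi(\cdot,\cdot\,;z)=\mathcal GF_0(\cdot,\cdot\,;z)$ and define
$$\alpha=2\langle\varphi_s\rangle+\langle Hq'\rangle,\qquad \mathcal R_2=-\mathcal R\langle\varphi_s\rangle+\big\langle3q\varphi^2-f_1\varphi-f_2^y\cdot\nabla\varphi-f_2^z\varphi_s\big\rangle.$$
The term $\langle Hq'\rangle$ is included only in the topographic case, where $f_2^y=\nabla H$. The functions $\mathcal R,\alpha,\mathcal R_2$ of $(y,z)$ are stationary random fields, bounded by $\lambda^C$ together with all derivatives.

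Replace $H(x)$ by $H(-x)$ in the first two cases of (1.2), and by $-H(-x)$ in the third. This preserves the law. It turns $F_0(y,s;0)$ into $-F_0(-y,-s;0)$, and likewise for $\varphi$. At the origin, therefore, $\alpha$ is unchanged while $\mathcal R$ and $\mathcal R_2$ change sign. Hence there is no mean drift at second order:
$$\mathbb E[\mathcal R_2+\alpha\mathcal R]=0.\tag{2.3}$$
We collect the outcome of the expansion in a lemma.

**Lemma 2.1.** *(i) Let $|\nabla h|\le\delta_1$, and let $h_t$, $\nabla^2h$ and all their derivatives be bounded by $\delta_2$, where $\varepsilon+\delta_1^2+|\beta'|\le\delta_2\le\delta_1\le\varepsilon^c$. Then there is $u=q(z-h)+o(1)$ such that $\mathcal N[u]\ge\beta'-\lambda^C\delta_1\delta_2$ wherever*
$$h_t-\Delta h-\varepsilon\mathcal R(y,h)\ge c_0\beta'.$$

*(ii) Let $h$ be independent of $t$, with all derivatives bounded by $\delta\in[\varepsilon,\varepsilon^c]$. Suppose that*
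$$e:=-\Delta h-\varepsilon\mathcal R(y,h)-\varepsilon(\nabla\alpha)(y,h)\cdot\nabla h-\varepsilon^2\mathcal R_2(y,h)$$
*satisfies $0\le c_0\beta'\le e\le\delta^2$. Then there is a stationary $u=q(z-h)+o(1)$ with $\mathcal N[u]\ge\beta'-\lambda^C\delta^3$.*

**Proof.** We suppress factors $\lambda^C$. In (i), $r_1$ and its spatial derivatives are $O(\delta_2)$, and $\partial_tr_1=O(\delta_1\delta_2)$. The claim follows from (2.2).

In (ii), take $r=r_1+\mathcal GN_2(r_1)$. The first term is $O(\delta)$ and the second is $O(\delta^2)$, so (2.2) holds with its last three terms replaced by $\langle N_2(r_1)\rangle q'+O(\delta^3)$. Fix $y_0$. The source term of $r_1$ differs from $\varepsilon F_0(y,s;h(y_0))$ by $O(\delta^2(1+|y-y_0|))$, together with its derivatives. Thus $r_1=\varepsilon\varphi(\cdot,\cdot\,;h(y_0))+O(\delta^2)$ at $y_0$, again with derivatives. Also $-\Delta h=\varepsilon\mathcal R+O(\delta^2)$. Substitution gives
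$$\langle N_2(r_1)\rangle=-\varepsilon\nabla\alpha\cdot\nabla h-\varepsilon^2\mathcal R_2+O(\delta^3).$$
Hence $\mathcal N[u]=(e-c_0\beta')q'+\beta'+O(\delta^3)$. $\Box$

### 2.2 The Melnikov function at the Larkin scale

We have $\mathcal R=\mathsf k*W$, where $\mathsf k$ is smooth, is supported in $|y|\le1$, and decays exponentially with its derivatives. Let a bar denote integration over $y$. Then $\bar{\mathsf k}(z)$ is a nonzero multiple of $\int\bar\rho(z+s)\varpi(s)\,ds$, where $\varpi=(qq'')'$, $qq'$ or $q'$ in the three cases of (1.2). Each $\varpi$ is asymptotic to a nonzero multiple of $e^{-\sqrt2s}$ as $s\to\infty$. Since $\rho\ge0$,
$$|\bar{\mathsf k}(z)|\le Ce^{-\sqrt2|z|},\qquad \lim_{z\to-\infty}e^{-\sqrt2z}\,\bar{\mathsf k}(z)\ne0.\tag{2.4}$$

In *Larkin coordinates*, $y$ is measured in units of $L$ and $t$ in units of $L^2$, while $z$ is unchanged. Then $y$ lies in a torus $\mathbb T$ of side $2\pi K$, and the forces become
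$$\mathcal S(y,z)=\varepsilon L^2\mathcal R(Ly,z),\qquad \mathcal S_2(y,z)=\varepsilon^2L^2(\mathcal R_2+\alpha\mathcal R)(Ly,z).$$
By (1.3), $\mathcal S=\mathsf k_L*W$, where $\mathsf k_L(y,z)=L^n\mathsf k(Ly,z)$ and $W$ now denotes the rescaled white noise. The force $\mathcal S$ is large pointwise, but it is nearly the divergence of a moderate field. The next lemma is proved in Appendix A.

**Lemma 2.2.** *W.o.p. there are smooth decompositions*
$$\mathcal S=\operatorname{div}_yX+m,\qquad |X|+|X_z|+|m|\le\lambda^2,\tag{2.5}$$
$$\mathcal S=\operatorname{div}_{y,z}Y+m',\qquad |Y|+K|m'|\le\lambda^2,\tag{2.6}$$
$$\mathcal S_2=\operatorname{div}_yX_2+m_2,\qquad |X_2|+|m_2|\le\varepsilon^{1/4}.\tag{2.7}$$

Along a graph, (2.5) reads
$$\mathcal S(y,h)=\operatorname{div}[X(y,h)]+O\big(\lambda^2(1+|\nabla h|)\big).\tag{2.8}$$
We combine this with a linear estimate in supremum norms. Let $w$ be a bounded solution of $w_t-\Delta w+M^2w=\operatorname{div}f+f'$ on $\mathbb T\times(-\infty,T]$, with $M\ge1$ and $\|\operatorname{div}f\|\le\varepsilon^{-5}$. Then
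$$M\|w\|+\|\nabla w\|\le C\big(1+\lambda\|f\|+\|f'\|/M\big).\tag{2.9}$$
This follows from Duhamel's formula and $\|\nabla^je^{\tau\Delta}\|\le C\tau^{-j/2}$, on moving the divergence onto the heat kernel for $\tau\ge\varepsilon^{10}$ only.

As a first consequence, a weak restoring force is enough to make a front follow a prescribed graph.

**Lemma 2.3.** *Assume (2.5). Let $\mathcal F(y,z,\xi)$ be smooth, with $|\mathcal F-\mathcal S|\le\lambda^C(1+|\xi|)$ for $|\xi|\le2/\varepsilon$. Let $g$ be smooth and bounded on $\mathbb T\times\mathbb R$, with $|\nabla g|\le M$ and $\Lambda\le M\le1/\varepsilon$. Then*
$$w_t-\Delta w+M^2w=\mathcal F\big(y,g+w,\nabla(g+w)\big)$$
*has a smooth solution with $M\|w\|+\|\nabla w\|\le\lambda^{C'}$. If $g$ is independent of $t$, then $w$ can be chosen independent of $t$.*

**Proof.** If $w$ obeys the stated bound, then by (2.8) the right-hand side equals $\operatorname{div}[X(y,g+w)]+O(\lambda^CM)$, with $C$ independent of $C'$. By (2.9), solving the linear equation maps this convex set of functions into itself when $C'$ is large. The right-hand side is bounded, so the map is continuous and compact for locally uniform convergence of $w$ and $\nabla w$. The Schauder–Tychonoff theorem gives a fixed point, which is smooth by parabolic regularity. The same argument applies in the class of stationary functions. $\Box$

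## 3 Coarsening below the critical size

Let $\kappa$ denote the sum of the principal curvatures of a boundary, positive for a ball.

**Theorem 3.1.** *Let $0<\nu<\theta$, $R=\varepsilon^{-\nu}$ and $\beta=b/R$, with $b\in\mathbb R$ fixed.*

*(i) Let $(D_\tau)_{0\le\tau\le\tau_0}$ be a smooth family of bounded open sets whose boundaries move with outward normal velocity $-\kappa+c_0b$. Let $\mathcal C$ be a compact subset of $\{(x,\tau):x\in D_\tau\}$. Then, w.o.p., every solution with $U(\cdot,0)\ge4/5$ on $RD_0$ satisfies*
$$U(Rx,R^2\tau)>3/4\qquad\text{for all }(x,\tau)\in\mathcal C.$$
*The lower bound improves to $1-o(1)$ when $R^2\tau>\lambda^2$.*

*(ii) Let $b=0$. Then, w.o.p., every solution with $U(\cdot,0)\ge4/5$ on $R\le|x|\le31R$ satisfies $U(x,16R^2)>3/4$ for all $|x|\le14R$.*

Suppose that the phase $-1$ initially occupies the exterior of $RD_0$. Then (i) also applies to $-U$, in the region between $\partial D_\tau$ and a large moving sphere. The two statements together show that the rescaled front converges to $\partial D_\tau$.

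**The proof of Theorem 3.1.** Put $\varrho=\sqrt{\Lambda R}$. We show that $U>3/4$ on a suitable compact space-time set $\mathcal D$.

In (i), let $\mathsf d(x,\tau)$ be the signed distance to $\partial D_\tau$, positive inside. Near the boundary, $\mathsf d_\tau-\Delta\mathsf d-c_0b\le C_1|\mathsf d|$. For a small fixed $\eta>0$, take
$$\mathcal D=\{(Rx,R^2\tau):\ \mathsf d(x,\tau)\ge\eta e^{(C_1+1)\tau}\}.$$
In (ii), take
$$\mathcal D=\{(x,t):\ 2R-t/(8R)\le|x|\le30R-t/R,\ \ 0\le t\le16R^2\}.$$

Both sets have the following property. For $(x_0,t_0)\in\mathcal D$ there are a frame with origin within $\varepsilon$ of $x_0$, and a function $g_0=v(t-t_0)+\frac12y\cdot By$, such that
$$|v|+|B|\le C/R,\qquad v-\operatorname{tr}B+c_0\beta\ge c/R,\qquad Z\cap\{z\ge g_0+1\}\subset\mathcal D.\tag{3.1}$$
Here
$$Z=\{|y|_\infty\le\varrho,\ \ |z|\le\Lambda^2,\ \ \max(0,t_0-\varrho^2)\le t\le t_0\}.$$
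Near a smooth part of $\partial\mathcal D$, this is Taylor's formula at the nearest boundary point, since $\varrho^3/R^2\to0$. Far from the boundary, $Z\subset\mathcal D$. For $|x_0|\le3R$ in (ii), point the $z$-axis along $x_0$. Then $|x|\ge|x_0|+z+|y|^2/(8R)-o(1)$ in $Z$, and we may take $g_0=-(t-t_0+|y|^2)/(8R)$.

By (1.4), $U>3/4$ on $\mathcal D$ for $t\le\lambda^2$. Suppose that $U$ first reaches $3/4$ on $\mathcal D$ at $(x_0,t_0)$. With $c$ as in (3.1), put
$$g=g_0+\frac c{10R}\big(|y|^2+t_0-t\big)-\frac{c\Lambda}{40}.$$
Extend $g$ from $Z$ using cutoffs in $y/\varrho$ and $(t-t_0)/\varrho^2$. Then $|\nabla g|\le C\sqrt{\Lambda/R}$, while $g_t$, $\nabla^2g$ and their derivatives are $O(1/R)$.

Apply Lemma 2.3 with $\mathcal F=\mathcal S$ and $M=CL\sqrt{\Lambda/R}$, and return to the original coordinates. We obtain $h=g+w$ with $|w|\le1$. By interior Schauder estimates, all derivatives of $w$ are bounded by $\lambda^C/L$. The restoring force is
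$$M^2|w|/L^2\le\lambda^C\sqrt{\Lambda/R}\,/L=o(1/R),$$
because $R$ is smaller than $L^2$ by a power of $\varepsilon$. Hence, in $Z$,
$$h_t-\Delta h-\varepsilon\mathcal R(y,h)\ge-c_0\beta+c/(3R).$$
Lemma 2.1(i) applies with $\delta_1=\lambda^C\sqrt{\Lambda/R}$ and $\delta_2=\lambda^{C'}(1/L+\Lambda/R)$, and its error term is again $o(1/R)$. It provides $u=q(z-h)+o(1)$ with $\mathcal N[u]+\beta\ge\varepsilon^3$ in $Z$.

We now check the collar. Near the top face, $z\ge g_0+1$. Near the bottom face, $u<-3/4$. For $t\le\lambda^2$ we have $U>3/4$ by (1.4). In the rest of the collar, $|y|^2+t_0-t\ge0.9\,\Lambda R$, so $h\ge g_0+c\Lambda/20$, and $u>-3/4$ implies $z\ge g_0+1$. By (3.1), Lemma 1.2 applies. Since $h(0,t_0)\le1-c\Lambda/40$, it gives $U(x_0,t_0)\ge1-o(1)$, a contradiction.

Thus $U>3/4$ on $\mathcal D$. The same comparison now gives $U\ge1-o(1)$ at every point of $\mathcal D$ with $t>\lambda^2$. $\Box$

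## 4 Pinning above the critical size

The main result of this article is that the exponent in Theorem 3.1 is optimal, and that beyond it the fronts stop for good.

**Theorem 4.1.** *Let $k\ge\nu>\theta$ and $|\beta|\le\varepsilon^\nu$. W.o.p. the following holds for all solutions $U$, all times $t_1\ge0$, and all balls $B(x_*,r)\subset B(0,\varepsilon^{-k})$ with $r\ge\varepsilon^{-\nu}$. If $U(\cdot,t_1)\ge4/5$ on $B(x_*,r)$, then*
$$U(x,t)>3/4\qquad\text{for all }|x-x_*|\le r-20\Lambda K\ \text{ and all }t\ge t_1.$$

Recall that $\Lambda K=\varepsilon^{-o(1)}$. We may apply the theorem, with an exponent between $\theta$ and $\nu$, to the interior and exterior balls of a smooth domain. This gives the following statement.

**Corollary 4.2.** *Let $D$ be a bounded open set with smooth boundary, $\nu>\theta$, $R=\varepsilon^{-\nu}$ and $|\beta|\le1/R$. Suppose that $U(\cdot,0)\ge4/5$ in $RD$ and $U(\cdot,0)\le-4/5$ outside $RD$, except within distance $1$ of the boundary. Then, w.o.p., for all $t\ge0$ and $|x|\le R^2$, we have $U>3/4$ in $RD$ and $U<-3/4$ outside $RD$, except within distance $21\Lambda K$ of the boundary.*

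The theorem rests on the existence of a stationary front that is curved, although no external force holds it. In Larkin coordinates, let
$$P(y)=\Lambda K\sum_{i=1}^n\big(1-\cos(y_i/K)\big).$$
Then $0\le P\le4\Lambda K$, $|\nabla P|\le2\Lambda$ and $|\Delta P|\le2\Lambda/K$.

**Lemma 4.3.** *W.o.p. there are a function $h$ on $\mathbb T$, with $P-1\le h\le P+\Lambda^{2/3}K$, and a stationary function $u=q(z-h(y/L))+o(1)$ of the original coordinates, such that $\mathcal N[u]\ge1/(6KL^2)$.*

**The proof of Theorem 4.1.** We may take $t_1=0$. Let $B'$ be the closed ball of radius $r-20\Lambda K$ about $x_*$. Suppose that $U$ first reaches $3/4$ on $B'$ at $(x_0,t_0)$. By (1.4), $t_0>\lambda^2$.

Choose a frame in which, up to the mesh of our family, $x_0=(0,\Lambda K/4)$ and the $z$-axis points from $x_0$ towards $x_*$. Let $\mathcal B=\{|y|_\infty\le KL,\ |z|\le10\Lambda K\}$. Since $(KL)^2/r\to0$, we have
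$$\mathcal B\subset B(x_*,r-\lambda^3),\qquad \mathcal B\cap\{z\ge\Lambda K/3\}\subset B'.$$
The function $u$ of Lemma 4.3 satisfies $\mathcal N[u]+\beta\ge\varepsilon^3$. Near the lateral faces of $\mathcal B$ we have $h\ge0.4\,\Lambda K$. So all points within $\lambda^2$ of $\partial\mathcal B$ at which $u>-3/4$ belong to $B'$. For $t\le\lambda^2$ we use (1.4). Lemma 1.2 on $\mathcal B\times[0,t_0]$ now gives $U(x_0,t_0)\ge u(x_0)-\varepsilon=1-o(1)$, a contradiction. $\Box$

The remainder of this section proves Lemma 4.3. We work in Larkin coordinates, and write $[f]_B$ for the root mean square of $f$ over $B$.

### 4.1 Traps hidden in the noise

Tile the period box (2.1) by *cells*
$$Q=\{|y-y_Q|_\infty\le2\Lambda^5,\ \ |z-z_Q|\le3\Lambda^8\},$$
adjusting the sides by factors $1+o(1)$. The cells are stacked in $n_c$ *columns*, with $K^n\le\Lambda^{10}n_c$. When discussing a single cell, we put its centre at the origin and write $B_r=\{|y|<r\}$. Its *core* is $B_{\Lambda^5}\times[-2\Lambda^8,2\Lambda^8]$.

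We first choose the vertical profile of a trap. For $\zeta\in C_c^\infty(\mathbb R)$, let $j=\bar{\mathsf k}*\zeta$. By (2.4), $\lim_{z\to-\infty}e^{-\sqrt2z}j(z)$ is a nonzero multiple of $\int e^{-\sqrt2z}\zeta\,dz$. On the other hand, $\int_{-\infty}^0j$ is the integral of $\zeta$ against a nonzero bounded function. These two linear functionals are independent. We can therefore fix $\zeta$ such that
$$\int_{-\infty}^0j\,dz=2,\qquad j(z)<0\ \text{ for all sufficiently negative }z.\tag{4.1}$$
A rising front is thus repelled from afar, but releases energy on reaching the centre of the trap.

Let $A=\ell^4$, and fix $0\le\psi\in C_c^\infty(B_1)$ with $\int\psi=1$. Let $\Gamma$ be the set of affine functions $\gamma(y)$ with integer coefficients and $|\gamma|\le\Lambda^8$ on $B_2$. Then $|\Gamma|\le C\Lambda^{24}$. The trap along $\gamma$ is
$$\zeta_\gamma(y,z)=A^3\psi(y)\,\zeta(z-\gamma(y)).$$
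Its squared $L^2$ norm is $\varsigma=C\ell^{24}$, independently of $\gamma$.

Let $\mathcal S_Q$ be the part of $\mathcal S$ generated by the noise in $Q$, and put
$$E_Q(v)=\int_{B_{\Lambda^5}}\Big(\tfrac12|\nabla v|^2-\int_0^{v(y)}\mathcal S_Q(y,z)\,dz\Big)dy.$$
In most cells, a small change of unknown turns this into the Dirichlet energy, up to errors far smaller than $\lambda$. We prove this in Appendix B.

**Lemma 4.4.** *There is an event $G_Q$, depending only on the noise in $Q$ and of probability at least $1-\Lambda^{-4}$, on which the following holds.*

*(a) $\int\zeta_\gamma\,dW\le\varsigma$ for all $\gamma\in\Gamma$.*

*(b) There is a smooth function $\chi$ on the core, with $|\chi|+|\chi_z|\le\Lambda^{-39}$ and $|\nabla\chi|\le\lambda^2$. Write $\hat v=v-\chi(y,v)$. Let $B=B_r$ with $2\le r\le\Lambda^5$. Let $h,v$ be Lipschitz and equal outside $B$, with graphs over $B$ in the core. If $[\nabla h]_B$, $[\nabla v]_B$ and $|\xi|$ are at most $\Lambda^8$, then*
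$$\Big|E_Q(v)-E_Q(h)-\tfrac12\int_B\big(|\nabla\hat v|^2-|\nabla\hat h|^2\big)\Big|\le C\ell^2\int_B\big(1+|\nabla\hat v-\xi|+|\nabla\hat h-\xi|\big).\tag{4.2}$$

We now split the noise into a background and traps. Consider a cell that lies above the graph of $P+4$, and let $\mathsf P$ be the law of the noise in it. Let $\mathsf P_\gamma$ be the image of $(p/|\Gamma|)\,\mathsf P|_{G_Q}$ under translation by $\zeta_\gamma$, where
$$p=\Lambda^{100}/K.$$
By the Cameron–Martin formula, a translate of $\mathsf P$ by $\zeta_\gamma$ has density $\exp(\int\zeta_\gamma\,dW-\varsigma/2)$. By (a), the density of $\mathsf P_\gamma$ is therefore at most $pe^{2\varsigma}/|\Gamma|\le1/|\Gamma|$. Hence $\sum_\gamma\mathsf P_\gamma\le\mathsf P$.

Enlarging the probability space, we can attach to the cell a label $I_Q\in\Gamma\cup\{\emptyset\}$ with $\mathbb P(I_Q=\gamma,\ W\in\cdot)=\mathsf P_\gamma$. We do this independently in different cells, and give all lower cells the label $\emptyset$. The *background* is $\tilde W=W-\sum_Q\zeta_{I_Q}$, with $\zeta_\emptyset=0$. In each of the upper cells,
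$$\mathbb P(I_Q=\gamma,\ \tilde W\in\cdot)=(p/|\Gamma|)\,\mathsf P|_{G_Q},\qquad \mathbb P(I_Q=\emptyset,\ \tilde W\in\cdot)\le\mathsf P.$$
Call an upper cell *regular* if $\tilde W\in G_Q$. Given $\tilde W$, the labels are independent, and
$$\mathbb P(I_Q\ne\emptyset)\le p,\qquad \mathbb P(I_Q=\gamma\mid\tilde W)\ge\frac p{2|\Gamma|}\quad\text{for regular }Q.\tag{4.3}$$

By Chernoff's inequality and the decay of $\mathsf k$, the following hold w.o.p.:

- Each column contains at most $\Lambda^{103}$ traps.
- At most $n_cK\Lambda^{-10}$ upper cells contain a trap or fail to be regular.
- $\mathcal S-\mathcal S_Q=O(\varepsilon^{10})$ on the core of each cell $Q$.

We assume these bounds, and those of Lemma 2.2, in all deterministic arguments below.

A tilde marks quantities computed from $\tilde W$. In the original coordinates, $H-\tilde H$ and all its derivatives are $O(A^3L^{-n/2})$. So the traps are negligible in the second-order terms: $\alpha-\tilde\alpha$, its derivatives, and $\mathcal S_2-\tilde{\mathcal S}_2$ are $O(\varepsilon^{0.3})$. At first order, for $|z|\le5\Lambda K$,
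$$\mathcal S=\tilde{\mathcal S}+\sum_QJ_Q+O(A^3\Lambda^8/L),\qquad J_Q=A^3\psi(y)\,j(z-I_Q(y)),$$
where $J_Q=0$ if $I_Q=\emptyset$.

Finally, we remove the part of each trap that is felt from afar. Multiply $j$ by a smooth step that rises from $0$ at $-A$ to $1$ at $-A+1$, and let $J_Q^\flat$ be the resulting force. By (4.1) and the bound on the number of traps, the function $D=\sum_Q(J_Q^\flat-J_Q)$ satisfies
$$D\ge0,\qquad \sup D+\sup_y\int D\,dz\le C\Lambda^{103}A^3e^{-A}\le1.\tag{4.4}$$
The truncation thus only pushes a front upwards. A front that stops in the truncated medium is also stopped by the true one.

### 4.2 A rising front and its dissipation

Let $\Psi$ be a smooth nonincreasing step, equal to $\lambda^{C_1}\Lambda$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. It will act as a floor. Put $a=\exp(\varepsilon\tilde\alpha(Ly,z))$ and
$$\Phi^0=\tilde{\mathcal S}+\tilde{\mathcal S}_2+K^{-1}+\Psi(z-P(y)),\qquad \Phi=\Phi^0+\sum_QJ_Q^\flat.$$
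For $|z|\le5\Lambda K$ we have
$$\Phi=\mathcal S+\mathcal S_2+D+K^{-1}+\Psi+O(\varepsilon^{1/4}).\tag{4.5}$$
Define
$$E(h)=\int_{\mathbb T}\Big(\tfrac12a(y,h)|\nabla h|^2-\int_0^h\Phi\,dz\Big)dy,$$
and define $E^0$ in the same way with $\Phi^0$. Note that $E^0$ depends on $\tilde W$ alone. We consider the gradient flow
$$ah_t=a\Delta h+\nabla_ya\cdot\nabla h+\tfrac12a_z|\nabla h|^2+\Phi(y,h).\tag{4.6}$$
Since $\varepsilon L\le1$, we have $|\nabla_ya|+|a-1||\mathcal S|\le\lambda^C$ and $|a-1|+|a_z|\le\varepsilon\lambda^C$. As long as $|\nabla h|\le2/\varepsilon$, equation (4.6) therefore has the form
$$h_t-\Delta h=\operatorname{div}[X(y,h)]+O\big(\lambda^C(\Lambda+|\nabla h|)\big).\tag{4.7}$$

To obtain an initial condition, apply Lemma 2.3 with $g=P$, $M=2\Lambda$ and
$$\mathcal F=a^{-1}\big(\nabla_ya\cdot\xi+\tfrac12a_z|\xi|^2+\tilde{\mathcal S}+\tilde{\mathcal S}_2+K^{-1}\big).$$
This gives $h_0$ with $|h_0-P|\le1$, $|\nabla(h_0-P)|\le\lambda^C$ and $|\Delta h_0+\mathcal F|\le\lambda^C\Lambda$. These conditions involve only $\tilde W$, so we choose $h_0$ as a function of $\tilde W$. For $C_1$ large, $h_0$ is a strict subsolution of (4.6). The solution starting from $h_0$ then has $h_t>0$.

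Let $T\le\infty$ be the first time at which one of the following occurs:

- The mean of $h-P$ reaches $K$.
- $\max(h-P)$ reaches $\Lambda K$.
- $\max|\nabla h|$ reaches $\Lambda^2K$.

Our aim is to show that $T=\infty$.

The graphs of $h(t)$ foliate the region that they sweep out up to time $T$. On this region, define the *dissipation measure* $\mu=ah_t\,dy\,dz$. The mass swept out by time $t$ is $E(h_0)-E(h(t))$. Moreover, if $T<\infty$, $t\le T$, and $v$ is Lipschitz with $h_0\le v\le h(T)$, then
$$E(h(t))-E(v)\le\mu\big(\{h(y,t)<z<v(y)\}\big).\tag{4.8}$$
In words, any energy that could be released just ahead of the front is later dissipated there.

To prove (4.8), let $\xi(y,z)$ be the slope of the graph through $(y,z)$, and consider Hilbert's vector field
$$\Big(-a\xi,\ -\tfrac12a|\xi|^2-\int_0^z\Phi\Big).$$
By (4.6), its divergence is $-ah_t$. Its upward flux through the graph of $v$ is $E(v)-\frac12\int a|\nabla v-\xi|^2$, and through that of $h(t)$ it is $E(h(t))$. The divergence theorem gives (4.8).

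We need two more elementary estimates. First, let $h$ and $v$ lie between $P-1$ and $P+\Lambda K$. Let $B$ be either $\mathbb T$ or a ball outside which they agree. By (4.5), (4.4), (2.6), (2.7) and the divergence theorem,
$$\Big|\int_B\int_h^v\Phi\,dz\,dy\Big|\le\lambda^C\int_B\big(\Lambda+|\nabla h|+|\nabla v|\big).\tag{4.9}$$
Second, let $B$ be a ball of radius $r$, or $\mathbb T$ with $r=K$. Since $n\le2$, Poincaré's inequality on dyadic scales gives, for $y\in B$ and $0<s<r$,
$$\big|\text{mean of }v\text{ on }B\cap B_s(y)-\text{mean of }v\text{ on }B\big|\le Cr\log(2r/s)\,[\nabla v]_B.\tag{4.10}$$
Taking $s=\varepsilon$, we find $\operatorname{osc}_Bv\le C\lambda r[\nabla v]_B+1$ whenever $|\nabla v|\le\varepsilon^{-1/2}$.

**Lemma 4.5.** *For $t\le T$,*
$$\mu(\mathbb T\times\mathbb R)+\int_{\mathbb T}|\nabla(h-P)|^2\le\lambda^C\Lambda K^n,\qquad -1\le h-P\le\lambda^C\Lambda^{1/2}K.\tag{4.11}$$
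*If $T<\infty$, then the mean of $h(T)-P$ equals $K$.*

**Proof.** Put $w=h-P$. Then $w\ge-1$, and the mean of $w$ is at most $K$. Hence $|\int\nabla P\cdot\nabla w|=|\int w\Delta P|\le C\Lambda K^n$. Replacing $a$ by $1$ changes the energy by $o(1)$. The energy identity and (4.9) give
$$\big(E(h_0)-E(h)\big)+\tfrac12\int|\nabla w|^2\le\lambda^C\Big(\Lambda K^n+\int|\nabla w|\Big).$$
This proves the first bound in (4.11), and the second follows from (4.10).

Extend $h$ by $h_0$ to negative times, so that (4.7) remains valid. Add $M^2h$ to both sides of (4.7), with $M$ a large power of $\lambda$, and apply (2.9). The gradient term on the right is absorbed, and we obtain $\|\nabla h\|\le\lambda^C\Lambda K<\Lambda^2K$. Only the first alternative in the definition of $T$ remains. $\Box$

### 4.3 The shape of the front as it passes a cell

Let $Q$ be regular and $\gamma\in\Gamma$. We call the pair $(Q,\gamma)$ *ready* at time $t$ if there is a Lipschitz function $v$, equal to $h(t)$ outside $B_2$, such that the graphs of $v$ and $h(t)$ over $B_2$ lie in the core, and
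$$h(t)<\gamma-A\ \text{ and }\ |v-\gamma|\le\Lambda^{-1}\ \text{ on }\bar B_1,\qquad E^0(v)\le E^0(h(t))+A^3.\tag{4.12}$$
So the front has not yet touched the site of the trap, but could be moved onto it at moderate cost. Readiness depends only on $\tilde W$ and $h(t)$.

**Lemma 4.6.** *If $T<\infty$, then at least $n_cK\Lambda^{-10}$ cells $Q$ lie below $h(T)$, have $I_Q=\emptyset$, and belong to a pair that is ready at some time before $T$.*

**Proof.** We use Campanato's iteration twice. Given a function $g$ and concentric balls $B_r$, let $g_r$ be harmonic in $B_r$ with the boundary values of $g$. Put
$$\delta(r)=[\nabla(g-g_r)]_{B_r},\qquad \operatorname{ex}(r)=\min_\xi[\nabla g-\xi]_{B_r}.$$
Interior estimates for harmonic functions give $\operatorname{ex}(\vartheta r)\le C\vartheta\operatorname{ex}(r)+C\vartheta^{-n/2}\delta(r)$. Consequently there is $c_*>0$ with the following property. If $\delta(r)\le\eta+c_*\operatorname{ex}(r)$ on $[r_1,r_2]$, then on this interval
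$$\operatorname{ex}(r)\le C\eta+C(r/r_2)^{1/2}\operatorname{ex}(r_2),\qquad [\nabla g]_{B_r}\le C[\nabla g]_{B_{r_2}}+C\eta\log(2r_2/r).\tag{4.13}$$

*Step 1: columns in which the front is never steep.* Let $\mathsf m$ be the sum of the projection of $\mu$ on $\mathbb T$ and the measure $(|\nabla h_0|^2+|\nabla h(T)|^2)\,dy$. Its mass is at most $C\Lambda^2K^n$. By the maximal inequality, all $y$ outside a fraction $C/\Lambda$ of $\mathbb T$ satisfy
$$\mathsf m(B_r(y))\le\Lambda^3r^n\qquad\text{for }1\le r\le K.$$
By Lemma 4.5, $h(T)-P\ge K/2$ on a fraction at least $\lambda^{-C}\Lambda^{-1/2}$ of $\mathbb T$. Hence at least $n_c/\Lambda$ columns lie over a point $y_*$ with both properties.

Fix such a point and any $t\le T$. Take $g=h(t)$ and balls centred at $y_*$. In $B_r$, let $v$ be $g_r$ truncated below by $h_0$ and above by $h(T)$, and let $v=g$ elsewhere. Then
$$\int_{B_r}|\nabla v|^2\le\int_{B_r}|\nabla g_r|^2+\mathsf m(B_r).$$
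So (4.8) and (4.9) give $\delta(r)^2\le C\Lambda^3+\lambda^C\sigma$, where $\sigma=\sup_{1\le r\le K}[\nabla g]_{B_r}$. By (4.11), $[\nabla g]_{B_K}\le C\Lambda$. Thus (4.13) yields $\sigma\le\lambda^C(\Lambda^{3/2}+\sigma^{1/2})$, and therefore $\sigma\le\lambda^C\Lambda^{3/2}$.

It follows that, in these columns and at all times, $[\nabla h]_{B_{\Lambda^5}}\le\Lambda^2$, and $h$ oscillates by at most $\Lambda^7$ across the column. Together these columns contain at least $c\,n_cK\Lambda^{-9}$ cells that lie between $P+4$ and $h(T)$. Discard those that contain a trap or are not regular. Discard also those with $\mu(Q)>1$, of which there are at most $\Lambda^{12}n_c$ by (4.11). At least $n_cK\Lambda^{-10}$ cells remain.

*Step 2: the front is nearly affine.* Fix a remaining cell, and let $h$ be the front at the time when it passes through the centre. We have $[\nabla h]_{B_r}\le\Lambda^7$ for $2\le r\le\Lambda^5$.

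On the core, $\Psi=0$ and the traps of other cells are negligible. By (2.7), we may therefore replace $E_Q$ in (4.2) by $E^0$ or by $E$. Take $g=\hat h$, and define $v$ by $\hat v=g_r$ in $B_r$ and $v=h$ elsewhere. By the maximum principle, the graph of $v$ over $B_r$ lies in the core. So (4.8) gives $E(v)\ge E(h)-1$.

Now use (4.2), with $\xi$ the mean of $\nabla g$ on $B_r$. This gives $\delta(r)^2\le C\ell^2(1+\operatorname{ex}(r))$, hence $\delta(r)\le C\ell^2+c_*\operatorname{ex}(r)$. By (4.13), $\operatorname{ex}(2)\le C\ell^2$. Thus there is an affine function $\gamma_0$, with the same mean on $B_2$ as $\hat h$, such that
$$[\nabla(\hat h-\gamma_0)]_{B_2}\le C\ell^2.\tag{4.14}$$

*Step 3: a pointwise bound.* Let $s=\Lambda^{-8}$ and $y\in\bar B_1$. There is a function $\phi\ge0$, supported in $B_s(y)$, with $-\Delta\phi=\delta_y-\mathbf 1_{B_s(y)}/|B_s|$ and $\|\nabla\phi\|_1+\|\phi\|_2\le Cs$. Test (4.7) against $\phi$ and use $h_t>0$. It follows that $h(y)$ exceeds its mean on $B_s(y)$ by at most $\lambda^Cs\Lambda^7\le1$. By (4.10) and (4.14),
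$$h\le\gamma_0+C\ell^3\qquad\text{on }\bar B_1.$$

*Step 4: the competitor.* Obtain $\gamma\in\Gamma$ by rounding the coefficients of $\gamma_0+2A$. Since $A=\ell^4$, we have $h<\gamma-A$ on $\bar B_1$. Define $v$ by $\hat v=\hat h+\psi_1(\gamma-\hat h)$, where $\psi_1\in C_c^\infty(B_2;[0,1])$ equals $1$ on $B_1$. Then $|v-\gamma|\le\Lambda^{-39}$ on $\bar B_1$. By (4.14) and Poincaré's inequality, $[\nabla(\hat v-\gamma_0)]_{B_2}\le CA$.

Subtracting $\nabla\gamma_0$ from both gradients does not change the difference of the Dirichlet integrals in (4.2). Hence $E^0(v)-E^0(h)\le CA^2\le A^3$, and $(Q,\gamma)$ is ready. $\Box$

### 4.4 The front cannot avoid the traps

We condition on $\tilde W$ and reveal the labels as the front rises. For each upper cell $Q$ and each $\gamma\in\Gamma$, we ask "is $I_Q=\gamma$?" at the first time $t\le T$ at which $h\ge\gamma-A$ somewhere on $\bar B_1$. Simultaneous questions are taken in a fixed order.

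Until this time, a truncated trap along $\gamma$ exerts no force on the front. By uniqueness for (4.6), the evolution up to any question is therefore determined by $\tilde W$ and the earlier answers.

Call a question *promising* if its pair has been ready at some earlier time, and no earlier question about the same cell was answered yes. Whether a question is promising is known before it is answered. By (4.3), a promising question is answered yes with conditional probability at least $p/(2|\Gamma|)$. Moreover,
$$\frac p{4|\Gamma|}\,n_cK\Lambda^{-10}\ge\Lambda^{65}n_c.$$
By comparison with a binomial variable, the following holds w.o.p.: either there are fewer than $n_cK\Lambda^{-10}$ promising questions, or at least $\Lambda^{65}n_c$ of them are answered yes.

**The proof of Lemma 4.3.** Suppose that $T<\infty$. Each cell of Lemma 4.6 gives a promising question. So at least $\Lambda^{65}n_c$ promising questions are answered yes, and these concern distinct cells.

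Consider one of them, with $t$ and $v$ as in (4.12). By (4.1), the trap does work $(2-o(1))A^3$ between $h(t)$ and $v$. The traps of other cells are negligible there. Hence
$$E(v)-E(h(t))\le A^3-(2-o(1))A^3\le-1.$$
Unless this is the highest such cell in its column, the front later passes above $v$, so that $h_0\le v\le h(T)$. Then (4.8) gives $\mu(Q)\ge1$. The total dissipation is thus at least $(\Lambda^{65}-1)n_c$. But it is at most $\Lambda^{12}n_c$ by (4.11). This contradiction shows that $T=\infty$.

The front therefore increases to a smooth stationary solution $h$ of (4.6), which satisfies (4.11) and $|\nabla h|\le\Lambda^2K$. Return to the original coordinates. By interior elliptic estimates, all derivatives of $h$ are bounded by some $\delta=\varepsilon^{-o(1)}/L$, and we may take $\delta\ge K/L$.

In (4.6), the term $\varepsilon^2L^2\alpha\mathcal R$ of $\mathcal S_2$ cancels the leading part of $(a^{-1}-1)\mathcal S$. By (4.5), the quantity $e$ of Lemma 2.1(ii) therefore satisfies
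$$L^2e=a^{-1}\big(K^{-1}+D+\Psi\big)+O(\varepsilon^{1/4}).$$
Since $D,\Psi\ge0$, we have $1/(2KL^2)\le e\le\delta^2$. Apply Lemma 2.1(ii) with $\beta'=1/(5KL^2)$. Its error term is $\varepsilon^{-o(1)}L^{-3}$, so $\mathcal N[u]\ge1/(6KL^2)$. $\Box$

## 5 Discussion

**The impact on coarsening.** Theorems 3.1 and 4.1 give the higher-dimensional counterpart of the threshold $|\log\varepsilon|/\sqrt2$ of [4]. An isolated patch of radius $\varepsilon^{-\nu}$ disappears by time $16\varepsilon^{-2\nu}$ if $\nu<\theta$, and never disappears if $\nu>\theta$. The threshold is a power rather than a logarithm because the medium now competes with curvature, instead of with an exponentially weak attraction.

Our arguments are local, so they also apply in the interior of a large ball with Neumann boundary conditions. There (1.1) is a gradient flow, with weight $e^{\varepsilon H}$ in the topographic case, and solutions accumulate on stationary states. Corollary 4.2 then produces stationary patterns of every smooth shape.

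**The critical size itself.** We have not treated $\nu=\theta$, and we determine the critical size only up to a factor $\varepsilon^{o(1)}$. At $R=L^2$ we expect a curvature flow with dry friction, in which a front moves only where its curvature exceeds a threshold. Nor have we determined the statistics of the pattern that is left behind by finely mixed initial data.

**Other heterogeneities and dimensions.** The Gaussian law is used mainly to extract the traps, through the Cameron–Martin formula. The form of $F$ enters the argument mainly through (2.3) and (2.4). For $d=4$, the scaling argument predicts a critical size $\varepsilon^{-4}$. This would require a front equation of higher order and a renormalisation over many scales.

**Implications for ecosystem dynamics.** In this model, terrain roughness with no preferred direction protects large patches, and it keeps protecting them under an adverse bias of size up to $\varepsilon^{4/3+o(1)}$. Small patches behave as on flat ground. Whether this persists in the two-component models discussed in [4] is open, since they lack the comparison principle on which our barriers rely.

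## A The proof of Lemma 2.2

We use two standard facts. A Gaussian variable exceeds $t$ standard deviations with probability at most $2e^{-t^2/2}$. A centred polynomial of degree two in a Gaussian field does so with probability at most $Ce^{-ct}$ [19]. All fields below have derivatives bounded by $\varepsilon^{-C}$ w.o.p. So a pointwise bound that holds w.o.p. becomes uniform by a union bound over a grid.

Let $(\eta,\omega)$ be the Fourier variables dual to $(y,z)$. For white noise on $\mathbb R^d$, the field obtained from $\mathcal S$ by a Fourier multiplier $\mathsf b$ has variance at most
$$C\int|\mathsf b(\eta,\omega)|^2\big(1+|\eta|/L+|\omega|\big)^{-20}\,d\eta\,d\omega.\tag{A.1}$$
For the periodic noise, the integral becomes a Riemann sum of mesh at most $1/K$. For the multipliers in this appendix it obeys the same bounds.

For (2.5), take $m=(1-\Delta_y)^{-1}\mathcal S$ and $X=-\nabla_ym$. By (A.1), the variances of $m$, $X$ and $X_z$ are $O(\lambda)$.

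For (2.6), put $f=(K^{-2}-\Delta_{y,z})^{-1}\mathcal S$, $Y=-\nabla_{y,z}f$ and $m'=K^{-2}f$. The variance of $Y$ is $O(\lambda)$, and that of $m'$ is $O(K^{-n-1})$.

For $n=1$, (2.7) holds with $X_2=0$, since $|\mathcal S_2|\le\varepsilon^{2/3}\lambda^C$. For $n=2$ we have $\varepsilon L=1$, and $\mathcal S_2$ is centred by (2.3). The field $\mathcal R_2+\alpha\mathcal R$ is an integral of products of two Gaussian fields. Their covariances decay exponentially in $y$, by the finite range of $H$ and the decay of the kernel of $\mathcal G$. By Wick's formula, the same is true of $\mathcal R_2+\alpha\mathcal R$.

Let $m_2$ be the mollification of $\mathcal S_2$ in $y$ at the scale $L^{-1/2}$, which is $L^{1/2}$ in the original coordinates. Its variance is $O(1/L)$, so $|m_2|\le\lambda^2L^{-1/2}$ w.o.p. The difference $\mathcal S_2-m_2$ is the divergence of a field bounded by $CL^{-1/2}\sup|\mathcal S_2|$. This proves (2.7). $\Box$

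## B The proof of Lemma 4.4

Let $s=\Lambda^{-40}$. We separate the scales below and above $s$ by setting
$$\chi=\int_0^{s^2}e^{\tau\Delta_y}\mathcal S_Q\,d\tau,\qquad f=e^{s^2\Delta_y}\mathcal S_Q,\qquad\text{so that}\quad\mathcal S_Q=-\Delta_y\chi+f.$$
For $\xi\in\mathbb Z^n$ with $|\xi|\le2\Lambda^8$, put $f_\xi(y,z)=f(y,z+\xi\cdot y)$. Then $f_\xi=\operatorname{div}_{y,z}Y_\xi+m_\xi$, where
$$Y_\xi=-\nabla_{y,z}(s^2-\Delta_{y,z})^{-1}f_\xi,\qquad m_\xi=s^2(s^2-\Delta_{y,z})^{-1}f_\xi.$$

Let $G_Q$ be the event that (a) holds, together with the following three conditions.

1. On the ball of radius $\Lambda^{14}$, for all $\xi$ as above,
$$|\chi|+|\chi_z|\le\ell s^{2-n/2},\qquad |f|\le\ell s^{-n/2},\qquad |Y_\xi|\le\ell^2,\qquad |m_\xi|\le\ell s.$$
2. On the core, $|\nabla\chi|+|\nabla\chi_z|\le\lambda^2$.
3. Let $\square\subset B_{\Lambda^5}$ be any cube of the grid of mesh $s^{1/2}$, and let $|z|\le2\Lambda^8$. Then the mean of $|\nabla\chi(\cdot,z)|^2$ over $\square$ is within $1$ of a deterministic constant $c_\varepsilon=O(\lambda)$.

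**The probability of $G_Q$.** Condition (a) fails with probability at most $|\Gamma|e^{-\varsigma/2}$.

Restricting the noise to $Q$ only decreases variances. By (A.1), the variances of $\chi$ and $\chi_z$ are $O(s^{4-n})$, that of $f$ is $O(s^{-n})$, and that of $m_\xi$ is $O(s^{n+1})$. The variance of $Y_\xi$ is at most
$$C\int\frac{e^{-2s^2|\eta|^2}(1+|\omega|)^{-20}}{s^2+|\eta+\omega\xi|^2+\omega^2}\,d\eta\,d\omega\le C\ell,$$
since by rearrangement the integral over $\eta$ is largest for $\xi=0$. The increments of all these fields over a distance $r$ have variance at most $\Lambda^Cr$. By Dudley's entropy bound and Gaussian concentration [22], condition 1 fails with probability at most $\Lambda^Ce^{-c\ell^2}$.

The fields in condition 2 have variance $O(\lambda)$, so it holds w.o.p.

For condition 3, extend the noise in $Q$ to a white noise on $\mathbb R^d$. W.o.p. this changes $\nabla\chi$ on the core by $O(\varepsilon^{10})$. Let $c_\varepsilon$ be the mean square of the resulting stationary field. At fixed $z$, its spectral density is at most $C|\eta|^2\min(s^4,|\eta|^{-4})$. By Plancherel's theorem, the square of its covariance has integral $O(s^{4-n})$. By Wick's formula, the mean of $|\nabla\chi|^2$ over $\square$ has variance $O(s^{4-n}/|\square|)=O(s)$. So condition 3 holds w.o.p., as in Appendix A.

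Altogether, $\mathbb P(G_Q)\ge1-\Lambda^{-4}$.

**The energy estimate.** Apply the divergence theorem to $-\Delta_y\chi$ between the graphs of $h$ and $v$, and complete the square. This gives
$$E_Q(v)-E_Q(h)=\mathcal I(v)-\mathcal I(h)-\int_B\int_h^vf\,dz\,dy,$$
where
$$\mathcal I(v)=\tfrac12\int_B|\nabla v-(\nabla\chi)(y,v)|^2-\tfrac12\int_B|(\nabla\chi)(y,v)|^2.$$

We have $\nabla\hat v=\nabla v-(\nabla\chi)(y,v)-\chi_z\nabla v$. The first integral in $\mathcal I(v)$ therefore differs from $\int_B|\nabla\hat v|^2$ by at most $C\Lambda^{-39}\Lambda^{16}|B|$.

In the second integral, replace $v$ by its mean on each grid cube inside $B$. By condition 2 and Poincaré's inequality, the error is at most $C\lambda^4s^{1/2}\Lambda^8|B|$. The cubes that meet $\partial B$ contribute at most $C\lambda^4s^{1/2}|B|$. By condition 3, the second integral is thus $c_\varepsilon|B|+O(|B|)$. The term $c_\varepsilon|B|$, which diverges for $n=2$, is the same for $v$ and $h$, and cancels.

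Finally, replace the limits $h,v$ in the integral of $f$ by $\hat h,\hat v$. By condition 1, this changes it by at most $2\ell^2s^{2-n}|B|\le2\ell^2|B|$. Round $\xi$ to an integer vector, which affects only the constant in (4.2). Shear by $\xi$ and apply the divergence theorem to $Y_\xi$. We obtain
$$\Big|\int_B\int_{\hat h}^{\hat v}f\,dz\,dy\Big|\le\ell^2\int_B\big(2+|\nabla\hat v-\xi|+|\nabla\hat h-\xi|\big)+C\ell s\Lambda^8|B|.$$
This proves (4.2). $\Box$
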